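\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dif}{\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\D}{\nabla}
\newcommand{\pt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\frD}{\mathfrak D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Global Existence and Asymptotic Behavior of Large Weak Solutions\\
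to the 3D Full Compressible Navier--Stokes Equations\\
for the Ideal Gas with Density-dependent Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional full compressible Navier--Stokes equations for the ideal polytropic gas have a global weak solution for periodic initial data of arbitrary size, with vacuum allowed. The shear viscosity is constant, the bulk viscosity grows like $\rho^\beta$ with $\beta>\frac32$, and the heat conductivity is proportional to $\theta^b$ with $b>\frac13$. The pressure is exactly $R\rho\theta$. In contrast with the large-data theories of Feireisl, of Feireisl and Novotn\'y, and of Bresch and Desjardins, no elastic, radiative or cold pressure is added. In contrast with the theorem of Li, Lu, Shang and Yu, the density need not be close to a large constant. The integrability of the density comes from the viscous dissipation instead of the energy, and its compactness from a closed equation for its Young measure. We also show, with no further assumption, that these solutions converge to the constant state determined by their mass, momentum and energy.
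\end{abstract}

\section{Introduction}

Let $\Omega=\R^3/\mathbb Z^3$. We study the full compressible Navier--Stokes system
\begin{equation}\label{FCNS}
\begin{cases}
\pt\rho+\div(\rho u)=0,\\[3pt]
\pt(\rho u)+\div(\rho u\otimes u)+\D P=\div\T,\\[3pt]
\pt(\rho\mathcal E)+\div(\rho\mathcal Eu+Pu)=\div(\T u)+\div(\kappa\D\theta)
\end{cases}
\end{equation}
in $(0,\infty)\times\Omega$ for the density $\rho$, the velocity $u$ and the temperature $\theta$ of an ideal polytropic gas. The pressure, the specific total energy and the specific entropy are
\begin{equation}\label{EOS}
P=R\rho\theta,\qquad \mathcal E=c_v\theta+\tfrac12|u|^2,\qquad s=c_v\ln\theta-R\ln\rho,
\end{equation}
with constants $R,c_v>0$. We choose the unit of temperature so that $c_v=1$. With $\frD(u)=\frac12(\D u+(\D u)^\top)$, the viscous stress and the heat conductivity are
\begin{equation}\label{coef}
\T=2\mu\frD(u)+\lambda(\rho)\div u\,\mathbb I_3,\qquad \kappa=\kappa_0\theta^b,
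\end{equation}
where $\mu,\kappa_0,b$ are positive constants and $\lambda\in C^1([0,\infty))$. We write $\nu(\rho)=2\mu+\lambda(\rho)$ and assume that, for some $C_0\ge1$ and $\beta>1$,
\begin{equation}\label{growth}
2\mu+3\lambda(\rho)\ge0,\qquad C_0^{-1}(1+\rho^\beta)\le\nu(\rho)\le C_0(1+\rho^\beta),\qquad |\lambda'(\rho)|\le C_0(1+\rho^{\beta-1}).
\end{equation}
The main example is the law $\lambda=\rho^\beta$ of Vaigant and Kazhikhov. The bulk viscosity $\lambda+\frac23\mu$ may vanish at low density; for instance, it may be a multiple of $\rho^2$.

For constant coefficients, Kazhikhov and Shelukhin \cite{KS} solved the one-dimensional problem with large data in 1977. In three dimensions, Matsumura and Nishida \cite{MN} obtained global smooth solutions near a constant state in 1980. Hoff \cite{Hoff} treated small discontinuous data in 1997, and Huang and Li \cite{HL18} treated data of small energy with vacuum in 2018. Large data with spherical or cylindrical symmetry were considered by Hoff and Jenssen \cite{HJ}. Large smooth solutions may implode in finite time. This was proved by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for the isentropic equations, and recently by Gu and Huang \cite{GH} for the full system. It is therefore natural to look for weak solutions when the data are unrestricted.

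For isentropic flow with $P=\rho^\gamma$, Lions \cite{Lions} constructed global weak solutions in 1998, and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} reached the range $\gamma>\frac32$ in 2001. The extensions to heat-conducting fluids rely on a pressure with similar growth. In 2004, Feireisl \cite{F04} considered $P=P_e(\rho)+\theta P_\theta(\rho)$, where the elastic part $P_e$ grows like $\rho^\gamma$ with $\gamma>\frac32$ and the conductivity grows at least like $\theta^2$. In the theory of Feireisl and Novotn\'y \cite{FN}, the pressure is bounded below by a multiple of $\rho^{5/3}$ and contains a radiative term $\theta^4$. The ideal gas is excluded from both theories. Its energy and entropy bound only $\int\rho\ln\rho\,\dif x$, which is too little to pass to the limit in $\rho u\otimes u$.

Next we recall what is known for density-dependent viscosities. In 1995, Vaigant and Kazhikhov \cite{VK} obtained large strong solutions of the two-dimensional isentropic equations with constant $\mu$ and $\lambda=\rho^\beta$, $\beta>3$. Huang and Li \cite{HL16} lowered this to $\beta>\frac43$ in 2016. Very recently, Lei and Song \cite{LS} obtained large strong solutions of the two-dimensional full system with coefficients of the form \eqref{coef}. In three dimensions, the entropy of Bresch and Desjardins \cite{BD03} requires the shear and bulk viscosities to obey an algebraic relation. It led to the isentropic weak solutions of Vasseur and Yu \cite{VY} and of Li and Xin \cite{LX}, and to large spherically symmetric classical solutions \cite{CZZ,Lei}. For the full system, Bresch and Desjardins \cite{BD07} treated large data in 2007, after adding to $R\rho\theta$ a cold pressure which is singular at vacuum. In 2024, Li, Lu, Shang and Yu \cite{LLSY} kept the equation of state \eqref{EOS} and took both viscosities proportional to $\rho^\alpha$ with $\alpha>4$, and $\kappa$ constant. They proved that the Cauchy problem has a global strong solution for large initial velocity and temperature, provided that the initial density stays near a constant which is large in terms of the data.

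As far as we know, the literature contains no global existence theorem for \eqref{FCNS}--\eqref{EOS} in three dimensions with general large data, for any choice of the transport coefficients. We prove such a theorem. Our assumptions on the initial data are
\begin{equation}\label{data}
0\le\rho_0\in L^\beta(\Omega),\qquad M:=\int\rho_0\,\dif x>0,\qquad \theta_0>0,\qquad \rho_0\big(|u_0|^2+\theta_0+|\ln\theta_0|^2\big)\in L^1(\Omega).
\end{equation}
We denote the initial entropy by $s_0$ and set $E=\int\rho_0(\frac12|u_0|^2+\theta_0)\,\dif x$. As in \cite{FN}, the last equation in \eqref{FCNS} is expressed by the entropy inequality together with the conservation of total energy. We call $B\in C([0,\infty))\cap C^1((0,\infty))$ \emph{admissible} if $B(z)$ and $zB'(z)$ are bounded and $zB'(z)\to0$ as $z\to0$.

\begin{definition}\label{def}
A triple $(\rho,u,\theta)$ with $\rho,\theta\ge0$ is a global weak solution if, for every $T>0$,
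\begin{gather*}
\rho\in C_{\rm weak}([0,T];L^\beta),\qquad u,\ \theta^{b/2}\in L^2(0,T;H^1),\qquad \sqrt{\nu(\rho)}\div u\in L^2(0,T;L^2),\\
\rho\big(|u|^2+\theta+|\ln\theta|^2\big)\in L^\infty(0,T;L^1),
\end{gather*}
and the following statements hold.
\begin{itemize}
\item[(i)] For $B(z)=z$ and for every admissible $B$, in the sense of distributions and with initial value $B(\rho_0)$,
\begin{equation}\label{ren}
\pt B(\rho)+\div(B(\rho)u)=\big(B(\rho)-\rho B'(\rho)\big)\div u.
\end{equation}
\item[(ii)] The equation $\eqref{FCNS}_2$ holds in the sense of distributions with initial value $\rho_0u_0$.
\item[(iii)] For every nonnegative $\varphi\in C_c^\infty([0,\infty)\times\Omega)$,
\begin{equation}\label{entropy}
\int\rho_0s_0\varphi(0)\,\dif x+\int_0^\infty\!\!\int\Big(\rho s(\varphi_t+u\cdot\D\varphi)-\frac{\kappa_0}{b}\D\theta^b\cdot\D\varphi+\Big(\frac{\T:\D u}{\theta}+\frac{4\kappa_0}{b^2}|\D\theta^{b/2}|^2\Big)\varphi\Big)\dif x\,\dif t\le0.
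\end{equation}
Here $0/0=0$. If $b<1$, the term $\T:\D u/\theta$ is integrated over $\{\rho>0\}$ only.
\item[(iv)] $\int\rho(\frac12|u|^2+\theta)\,\dif x=E$ for almost every $t>0$.
\end{itemize}
\end{definition}

\begin{theorem}\label{th}
Assume \eqref{EOS}--\eqref{growth} with $\beta>\frac32$ and $b>\frac13$. Then for all initial data satisfying \eqref{data}, the system \eqref{FCNS} has a global weak solution. Moreover, there are constants $L$ and $C$ such that
\begin{equation}\label{global}
\begin{aligned}
&\operatorname*{ess\,sup}_{t>0}\int\rho\big(|\ln\rho|+|\ln\theta|\big)\dif x\\
&\qquad+\int_0^\infty\Big(\|\D u\|_{L^2}^2+\|\sqrt{\nu(\rho)}\div u\|_{L^2}^2+\|\D\theta^{b/2}\|_{L^2}^2+\|\theta\one_{\{\theta>L\}}\|_{L^3}\Big)\dif t\le C.
\end{aligned}
\end{equation}
\end{theorem}

\begin{remark}
No smallness, symmetry or lower bound is imposed on the data, and the adiabatic exponent $1+R$ is arbitrary. The condition $\beta>\frac32$ plays the role of $\gamma>\frac32$ in \cite{FNP,F04}. The range of $b$ contains the kinetic-theory exponents $b=\frac12$ for hard spheres and $b=1$ for Maxwellian molecules.
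\end{remark}

\begin{remark}
A smooth weak solution with $\rho,\theta>0$ solves \eqref{FCNS} classically. Indeed, multiplying the entropy inequality by $\theta$ and adding the kinetic energy balance gives $\eqref{FCNS}_3$ as an inequality, and (iv) forces equality. For $b\ge1$ the entropy production in \eqref{entropy} is the full one. For $b<1$ we do not recover its viscous part on the vacuum set.
\end{remark}

\begin{remark}
Theorem \ref{th} does not contain the result of \cite{LLSY}, which concerns strong solutions in $\R^3$ with a density-dependent shear viscosity and a constant conductivity. Our proof uses the constancy of $\mu$ and the growth of $\lambda$ and $\kappa$. It gives neither uniqueness nor regularity, and the case of constant coefficients is left open.
\end{remark}

We turn to the large-time behavior. In 2009, Villani \cite{Vil} proved convergence to equilibrium for large solutions on the torus, assuming that they remain uniformly smooth and that the density and temperature remain bounded below. In 2020, Zhang and Zi \cite{ZZ} obtained exponential convergence assuming uniform upper and lower bounds for these two quantities. In \cite{LLSY}, bounds of this type and decay rates were established in $\R^3$ in the regime of large density. For weak solutions, convergence is known for the equations of state of \cite{FN}; see \cite{FP}. Our second result is an unconditional statement for the ideal gas. Set
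\[
\bar u=\frac1M\int\rho_0u_0\,\dif x,\qquad \bar\theta=\frac EM-\frac12|\bar u|^2>0.
\]

\begin{theorem}\label{th2}
Under the assumptions of Theorem \ref{th}, every global weak solution obeying \eqref{global} satisfies
\begin{equation}\label{unif}
\sup_{t\ge0}\|\rho(t)\|_{L^\beta}+\int_0^\infty\big(\|\rho-M\|_{L^1}^2+\|u-\bar u\|_{H^1}^2\big)\dif t<\infty,
\end{equation}
and, for $1\le k<\beta$,
\begin{equation}\label{conv}
\lim_{t\to\infty}\Big(\|\rho(t)-M\|_{L^k}+\int_t^{t+1}\|\theta-\bar\theta\|_{L^3}\,\dif\tau\Big)=0.
\end{equation}
\end{theorem}

We now describe the main steps of the proofs and the earlier ideas on which they rest.
\begin{itemize}
\item Uniform estimates.

The continuity equation bounds the growth of $\|\rho^{\beta/2}\|_{L^2}$ by $\|\sqrt\nu\div u\|_{L^2}$. Thus the bulk viscosity can replace the missing elastic energy, provided that the total viscous dissipation is finite. This is not given by the energy, which is conserved, and the entropy controls the dissipation only with the weight $\theta^{-1}$. We remove the weight by estimating the work of the pressure in the hot region. The argument closes when $b>\frac13$.

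\item Compactness of the density.

The usual argument of \cite{Lions,FNP} uses that $\nu$ does not oscillate with $\rho$, and it is not available here. We apply Lions' identity for the effective viscous flux to $B(\rho)/\nu(\rho)$. This gives a closed equation for the Young measure of the density. Equations of this kind go back to Serre \cite{Serre}, and they were used for multi-fluid models in \cite{BHu,BHi}. We deduce that a variance $Z$ satisfies $|\dot Z|\le gZ$ with $g$ merely integrable. A logarithmic estimate in the spirit of \cite{CDL,BJ} then gives $Z=0$.

\item Construction of the solution.

The Young measure argument needs an exact continuity equation, so we avoid artificial diffusion of the density. We penalize $\|\div u\|_{L^\infty}$ instead. A related constraint appears in the work of Feireisl, Liao and M\'alek \cite{FLM}. The Galerkin limit is taken by monotonicity, with the time regularization of Landes \cite{Lan}. On the vacuum set we define the temperature through a weak limit, following an idea of \cite{F04}. We choose the limit of $\theta^b$, because the entropy flux is linear in this variable and the entropy production is convex in it when $b\ge1$.

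\item Asymptotic behavior.

The flux identity yields a Lyapunov functional comparable to $1+\int\rho^\beta\dif x$. All its error terms are controlled by the integrand in \eqref{global}.
\end{itemize}

Section \ref{sec2} contains notation and four lemmas. Theorem \ref{th} is proved in \S\ref{sec3}: the approximate solutions are estimated in \S\ref{sec31}, the Galerkin limit is taken in \S\ref{sec32}, the density is shown to be compact in \S\ref{sec33}, and the proof is completed in \S\ref{sec34}. Theorem \ref{th2} is proved in \S\ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{Notations and Inequalities}

We write $\Omega_T=(0,T)\times\Omega$, $\int f=\int_\Omega f\,\dif x$ and $\iint f=\int_{\Omega_T}f\,\dif x\,\dif t$. Since $|\Omega|=1$, the mean value is $(f)_\Omega=\int f$. We abbreviate $\|\cdot\|_{L^k(\Omega)}$ to $\|\cdot\|_k$, $L^k(0,T;X)$ to $L^kX$, and $C([0,T];X)$ to $CX$. We set
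\[
d=\div u,\qquad \dot f=f_t+u\cdot\D f,\qquad h(z)=\frac z{1+z},\qquad r=\frac{2\beta}{\beta+1}\in\Big(\frac65,2\Big),
\]
and we fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The function $\Delta^{-1}f$ is the mean-zero solution of $\Delta w=f-(f)_\Omega$, and $\cR_{ij}=\partial_i\partial_j\Delta^{-1}$. Repeated indices are summed. The spaces $L^r$ and $L^\beta$ embed compactly in $H^{-1}$. By \eqref{growth}, $\mu+\lambda\ge\nu/4$ and
\begin{equation}\label{diss}
\T:\D u=2\mu\big|\frD(u)-\tfrac d3\mathbb I_3\big|^2+\big(\lambda+\tfrac23\mu\big)d^2\ge0,\qquad
\int\T:\D u=\int\big(\mu|\D u|^2+(\mu+\lambda)d^2\big).
\end{equation}

\begin{lemma}\label{Poin}
Let $\rho\ge0$, $\int\rho=M$ and $\int\rho|\ln\rho|\le K$. If $f\in H^1$ vanishes on a set $A$ with $\int_A\rho\ge M/2$, then $\|f\|_6\le C(M,K)\|\D f\|_2$.
\end{lemma}
\begin{proof}
For $k>1$ we have $M/2\le k|A|+K/\ln k$, so $|A|\ge c(M,K)>0$. Now use $|A||(f)_\Omega|\le\|f-(f)_\Omega\|_1$ and the Sobolev--Poincar\'e inequality.
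\end{proof}

The next lemma is the chain rule of DiPerna and Lions \cite{DL}. For bounded $f$, the derivative $\dot f$ means $f_t+\div(fu)-fd$.

\begin{lemma}\label{DL}
Let $u\in L^2H^1$, and let $f\in L^\infty(\Omega_T;\R^m)$ be a weak solution of $\dot f=g\in L^1(\Omega_T)$ with initial value $f_0$. Then $f\in CL^k$ for $k<\infty$. For $\Phi\in C^1(\R^m)$, the function $\Phi(f)$ solves the same equation with right-hand side $\D\Phi(f)\cdot g$ and initial value $\Phi(f_0)$.
\end{lemma}

We also need the commutator lemma of \cite{FNP}.

\begin{lemma}\label{comm}
Let $f_n\wto f$ weakly-$*$ in $L^\infty(\Omega)$ and $m_n\wto m$ in $L^r(\Omega;\R^3)$. Then
\[
m_n^j\cR_{ij}f_n-f_n\cR_{ij}m_n^j\to m^j\cR_{ij}f-f\cR_{ij}m^j\quad\text{in }H^{-1}.
\]
\end{lemma}
\begin{proof}
We have
\[
m^j\cR_{ij}f-f\cR_{ij}m^j=(m^j-\cR_{jk}m^k)\cR_{ij}f-(f\delta_{ij}-\cR_{ij}f)\cR_{jk}m^k.
\]
In each product, the first factor is divergence free and the second is a gradient with respect to the index $j$. The div-curl lemma gives weak convergence in $L^k$ for $\frac65<k<r$, and $L^k$ embeds compactly in $H^{-1}$.
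\end{proof}

Finally we record the identity for the effective viscous flux in the form that we use. Let $\rho\in L^\infty L^\beta$, $u\in L^2H^1$ and $\sqrt\rho u\in L^\infty L^2$. Then $\rho u\in L^\infty L^r$, and we set
\[
\xi=\Delta^{-1}\div(\rho u),\qquad \cC=\cR_{ij}(\rho u^iu^j)-u^i\cR_{ij}(\rho u^j).
\]
The commutator does not change if a constant is subtracted from the factor $u^i$. Hence
\begin{equation}\label{xiC}
\|\xi\|_{r^*}\le C\|\rho u\|_r,\qquad \|\cC\|_{r_1}\le C\|\D u\|_2\|\rho u\|_r,\qquad r^*=\frac{3r}{3-r}>2,\qquad r_1=\frac{6r}{6+r}>1.
\end{equation}
Given $G\in L^1(\Omega_T)$, $m_0\in L^r$ and $\delta\ge0$, consider the following condition: for all smooth $\phi$ with $\phi(T)=0$,
\begin{equation}\label{mom}
\begin{aligned}
&\Big|\int m_0\cdot\phi(0)+\iint\Big(\rho u\cdot\phi_t+\rho u\otimes u:\D\phi-G\div\phi+\mu(d\div\phi-\D u:\D\phi)\Big)\Big|\\
&\qquad\le\delta\big(\|\div\phi\|_{L^2L^\infty}+\|\phi\|_{L^4(\Omega_T)}\big).
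\end{aligned}
\end{equation}
For $\delta=0$ and $G=\nu(\rho)d-P$, this is the weak form of $\eqref{FCNS}_2$.

\begin{lemma}\label{flux}
Assume \eqref{mom}, and put $\xi_0=\Delta^{-1}\div m_0$. Let $B\in L^\infty(\Omega_T)$ solve $B_t+\div(Bu)=S\in L^2(\Omega_T)$ with initial value $B_0$. Then for every smooth $\psi$ with $\psi(T)=0$,
\begin{equation}\label{fluxid}
\Big|\int\xi_0B_0\psi(0)+\iint\Big(\psi B\big(G-(G)_\Omega-\cC\big)+\xi\big(B\dot\psi+\psi S\big)\Big)\Big|\le C_T\delta\|\psi B\|_{L^\infty(\Omega_T)}.
\end{equation}
\end{lemma}
\begin{proof}
Take $\phi=\D\Delta^{-1}f$ in \eqref{mom}. The terms containing $\mu$ cancel, and we get
\[
\Big|\int\xi_0f(0)+\iint\Big(\xi f_t+f\big(G-(G)_\Omega-\cR_{ij}(\rho u^iu^j)\big)\Big)\Big|\le C_T\delta\|f\|_{L^\infty(\Omega_T)}.
\]
By density this holds for $f=\omega*(\psi B)$, where $\omega$ is an even mollifier in $x$, since $f\in H^1(0,T;C^k)$ for every $k$. For this $f$,
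\[
\iint\xi f_t=\iint\Big((\omega*\xi)(B\dot\psi+\psi S)+\psi Bu\cdot\D(\omega*\xi)\Big).
\]
We have $\xi\in L^\infty L^2$, $\partial_i\xi=\cR_{ij}(\rho u^j)\in L^\infty L^r$ and $u\in L^2L^6$. So we may let $\omega$ tend to the Dirac mass.
\end{proof}

\section{Global Existence of Large Weak Solution}\label{sec3}

Throughout this section we fix $q$ with $\max\{\frac43,b\}<q<1+b$. For $0<\eps\le1$ we choose smooth positive functions $\rho_{0,\eps},\theta_{0,\eps}$ and a trigonometric polynomial $u_{0,\eps}$ such that $\int\rho_{0,\eps}=M$ and, as $\eps\to0$,
\begin{equation}\label{appdata}
\rho_{0,\eps}\to\rho_0\ \text{in }L^\beta,\qquad
\sqrt{\rho_{0,\eps}}\,\big(u_{0,\eps},\sqrt{\theta_{0,\eps}},\ln\theta_{0,\eps}\big)\to\sqrt{\rho_0}\,\big(u_0,\sqrt{\theta_0},\ln\theta_0\big)\ \text{in }L^2,
\end{equation}
with norms bounded uniformly in $\eps$. To obtain them, truncate $u_0$ and $\ln\theta_0$, then smooth all the data, and take a diagonal sequence.

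Let $X_N$ be the space of real vector-valued trigonometric polynomials of degree at most $N$ in each variable, and let $\mathbb P_N$ be the orthogonal projection onto $X_N$. For $u\in X_N$, Bernstein's inequality gives $|d|\ge\frac12\|d\|_\infty$ on a ball of radius $c/N$. Hence
\begin{equation}\label{Bern}
\|d\|_\infty\le C\|d\|_{2N},\quad\text{with }C\text{ independent of }N.
\end{equation}
Define the penalty $\Pi=\eps\|d\|_{2N}^{2-2N}d^{2N-1}$, with $\Pi=0$ if $d\equiv0$. It is a Lipschitz function of $u\in X_N$, and
\begin{equation}\label{Pi}
\Pi d\ge0,\qquad \int\Pi d=\eps\|d\|_{2N}^2,\qquad \|\Pi\|_1\le\eps\|d\|_{2N},\qquad \int\Pi(d-f)\ge\frac\eps2\big(\|d\|_{2N}^2-\|f\|_\infty^2\big)
\end{equation}
for all $f\in L^\infty$. We look for $(\rho,u,\theta)$, with $u(t)\in X_N$ and initial data $(\rho_{0,\eps},u_{0,\eps},\theta_{0,\eps})$, such that
\begin{equation}\label{app}
\begin{cases}
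\rho_t+\div(\rho u)=0,\\[3pt]
\displaystyle\int\Big(\big(\rho\dot u+\eps|u|^2u\big)\cdot\phi+\mu\D u:\D\phi+\big((\mu+\lambda(\rho))d+\Pi-p\big)\div\phi\Big)=0\quad\text{for all }\phi\in X_N,\\[7pt]
\rho\dot\theta-\div(\kappa\D\theta)+pd=Q,
\end{cases}
\end{equation}
where
\[
p=\frac{R\rho\theta}{1+\eps\theta},\qquad Q=\T:\D u+\Pi d+\eps|u|^4\ge0.
\]
We denote the dissipation and the entropy production by
\[
\cD=\int Q=\int\big(\mu|\D u|^2+(\mu+\lambda)d^2+\eps|u|^4\big)+\eps\|d\|_{2N}^2,\qquad
\cS=\int\Big(\frac Q\theta+\frac{\kappa|\D\theta|^2}{\theta^2}\Big).
\]
Unless stated otherwise, $C$ is independent of $\eps$, $N$ and $T$, while $C_T$ may depend on $T$.

\begin{proposition}\label{key}
If $u_{0,\eps}\in X_N$, then \eqref{app} has a global classical solution with $\rho,\theta>0$. It conserves mass and total energy. There is $L_0\ge1$, independent of $\eps$ and $N$, such that
\begin{equation}\label{est1}
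\sup_{t\ge0}\int\rho\big(|\ln\rho|+|\ln\theta|\big)+\int_0^\infty\Big(\cS+\cD+\|\theta\one_{\{\theta>L_0\}}\|_{3q}^q\Big)\dif t\le C.
\end{equation}
Moreover, with $r_2=2q/(q+b)>1$,
\begin{equation}\label{est2}
\begin{aligned}
&\|\rho\|_{L^\infty L^\beta}+\|u\|_{L^2H^1}+\|\theta\|_{L^qL^{3q}}+\|\theta^b\|_{L^{r_2}W^{1,r_2}}+\|\sqrt\rho\ln\theta\|_{L^\infty L^2}\\
&\qquad+\|\rho\theta\|_{L^{12/11}(\Omega_T)}+\|pd\|_{L^1(\Omega_T)}+\|\pt\mathbb P_N(\rho u)\|_{L^{4/3}H^{-3}}\le C_T.
\end{aligned}
\end{equation}
\end{proposition}

\subsection{Uniform estimates of the approximate solutions}\label{sec31}

In the next three lemmas, $(\rho,u,\theta)$ is a classical solution of \eqref{app} on $[0,T]$ with $\rho,\theta>0$. For $H\in W^{2,\infty}_{\rm loc}(0,\infty)$ we have
\begin{equation}\label{H}
\pt(\rho H(\theta))+\div\big(\rho H(\theta)u-H'(\theta)\kappa\D\theta\big)+H''(\theta)\kappa|\D\theta|^2=H'(\theta)(Q-pd).
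\end{equation}

\begin{lemma}\label{L1}
The mass and the energy $E_\eps=\int\rho(\frac12|u|^2+\theta)$ are constant in time, and
\[
\sup_{t\le T}\int\rho\big(|\ln\rho|+|\ln\theta|\big)+\int_0^T\cS\,\dif t\le C.
\]
\end{lemma}
\begin{proof}
The choice $\phi=u$ in \eqref{app} gives
\begin{equation}\label{kin}
\frac{\dif}{\dif t}\int\tfrac12\rho|u|^2+\cD=\int pd.
\end{equation}
Adding the integral of $\eqref{app}_3$ shows that $E_\eps$ is constant. Next take $H=\ln\theta$ in \eqref{H}. Since $R\rho-p/\theta=\eps p$,
\begin{equation}\label{appent}
\pt(\rho s)+\div(\rho su)-\frac{\kappa_0}b\Delta\theta^b=\frac Q\theta+\frac{\kappa|\D\theta|^2}{\theta^2}+\eps pd.
\end{equation}
By \eqref{kin}, $\int_0^t\int pd\ge-E_\eps$. Therefore
\[
R\int\rho\ln\rho-\int\rho\ln\theta+\int_0^t\cS\,\dif\tau\le C.
\]
The lemma follows because $\int\rho\ln^+\theta\le E_\eps$ and $\rho\ln\rho\ge-1$.
\end{proof}

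The following lemma removes the weight $\theta^{-1}$ from the viscous dissipation.

\begin{lemma}\label{L2}
Let $L_0=\max\{1,4M^{-1}\sup_\eps E_\eps\}$ and $A=A(t)=\{\theta>L_0\}$. Then
\[
\int_0^T\big(\cD+\|\theta\one_A\|_{3q}^q\big)\dif t\le C.
\]
\end{lemma}
\begin{proof}
Put
\[
W=\int_0^T\cD\,\dif t,\qquad I=\int_0^T\|\theta\one_A\|_{3q}^q\,\dif t,\qquad J=\int_0^T\|\theta\one_A\|_4^{4/3}\,\dif t.
\]
The set $\{\theta\le L_0/2\}$ carries at least half of the mass. We apply Lemma \ref{Poin} to $(\theta^{b/2}-(L_0/2)^{b/2})_+$ and to $(\theta^{q/2}-L_0^{q/2})_+$, and obtain
\begin{equation}\label{hot}
|A|^{1/3}\le C\cS,\qquad \|\theta\one_A\|_{3q}^q\le C\int_A|\D\theta^{q/2}|^2+C\cS.
\end{equation}
Since $\rho^2/\nu(\rho)\le C\rho^{2/3}$, H\"older's inequality gives, for every measurable $A'\subset\Omega$,
\begin{equation}\label{work}
\int_{A'}\frac{p^2}\nu\le C\int_{A'}(\rho\theta)^{2/3}\theta^{4/3}\le C\|\theta\one_{A'}\|_4^{4/3}.
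\end{equation}
In particular, $\iint\one_Ap|d|\le C\sqrt{WJ}$.

For $0<\eta\le1$ we use \eqref{H} with $H(0)=0$ and $H'(\theta)=1-\min\{1,(L_0/\theta)^\eta\}$. Then $0\le H\le\theta$, $0\le H'\le\one_A$ and $H''=\eta L_0^\eta\theta^{-1-\eta}\one_A$.

First let $\eta=1$. Then $1-H'\le L_0/\theta$ and $H''\le L_0/\theta^2$, so
\[
W=\iint(1-H')Q+\iint H'Q\le L_0\int_0^T\cS\,\dif t+E_\eps+\iint\one_Ap|d|\le C+C\sqrt{WJ}.
\]
Hence $W\le C+CJ$.

Next let $\eta=1+b-q\in(0,1)$. Then $H''\kappa|\D\theta|^2=c\one_A|\D\theta^{q/2}|^2$ with $c>0$, so
\[
c\iint\one_A|\D\theta^{q/2}|^2\le E_\eps+W+\iint\one_Ap|d|\le C+CJ.
\]
By \eqref{hot}, $I\le C+CJ$. Finally, $3q>4$, so $\theta^4\le\delta^3\theta^{3q}+C_\delta$ for every $\delta>0$. Together with \eqref{hot} this gives $J\le\delta I+C_\delta$. A small choice of $\delta$ bounds $I$, $J$ and $W$.
\end{proof}

\begin{lemma}\label{L3}
The estimate \eqref{est2} holds.
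\end{lemma}
\begin{proof}
The continuity equation gives
\[
\frac{\dif}{\dif t}\int\rho^\beta=-(\beta-1)\int\rho^\beta d\le C\Big(\int\rho^\beta\Big)^{1/2}\cD^{1/2},
\]
which bounds $\rho$ in $L^\infty L^\beta$. The bound for $u$ follows from
\begin{equation}\label{mean}
M|(u)_\Omega|\le\Big|\int\rho u\Big|+C\|\rho\|_{6/5}\|\D u\|_2.
\end{equation}
Lemma \ref{L2} bounds $\theta$ in $L^qL^{3q}\subset L^{4/3}L^4$. This gives the bound for $\rho\theta$, the bound for $pd$ by \eqref{work}, and the bound for $\D\theta^b=2\theta^{b/2}\D\theta^{b/2}$ by Lemma \ref{L1}.

The function $H=(\ln^-\theta)^2$ is convex and nonincreasing. So \eqref{H} and $\rho\le C\nu$ give
\[
\frac{\dif}{\dif t}\int\rho(\ln^-\theta)^2\le2R\int\rho|d|\ln^-\theta\le C\|\sqrt\rho\ln^-\theta\|_2\,\cD^{1/2}.
\]
Since $(\ln^+\theta)^2\le C\theta$, this bounds $\sqrt\rho\ln\theta$.

Finally, $\rho u\otimes u$, $\D u$, $\nu d$, $\Pi$, $p$ and $\eps|u|^3$ are all bounded in $L^{4/3}L^1$. The last bound in \eqref{est2} follows because $\mathbb P_N$ is a contraction on $H^3\subset W^{1,\infty}$.
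\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Only existence remains. In this proof constants may depend on $\eps$ and $N$. Let $v:[0,\tau]\to X_N$ have Lipschitz constant at most $K$, with $v(0)=u_{0,\eps}$, $\tau\le1$ and $K\tau\le1$. Solve $\eqref{app}_1$ with velocity $v$ by characteristics, and consider $\eqref{app}_3$ with this density and with $v$ in place of $u$. Spatially constant sub- and supersolutions bound $\theta$ above and away from zero. The equation is therefore uniformly parabolic, and it has a unique classical solution \cite[Chapter V]{LSU}.

Now define $u$ by $\eqref{app}_2$, keeping $u$ in the term $\rho u_t$ and using $v$ in all the other terms. Since $p\le R\rho/\eps$, the size of $u_t$ is bounded by a constant $K$ depending only on $\|v(0)\|_2$ and the initial bounds for $\rho^{\pm1}$. The map $v\mapsto u$ is continuous in the uniform norm, by the parabolic estimates and uniqueness. Schauder's theorem gives a fixed point.

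By Lemma \ref{L2} and \eqref{Bern}, $\|d\|_\infty$ is integrable on bounded time intervals. So $\rho^{\pm1}$ stays bounded there, and so does $\|u\|_2$ by the conservation of energy. The solution can thus be continued for all time.
\end{proof}

The next lemma will be applied twice.

\begin{lemma}\label{L4}
Let $(\rho_n,u_n,\theta_n)$ solve \eqref{app} with parameters $\eps_n$ and $N_n\to\infty$. There are a subsequence and a triple $(\rho,u,\theta)$ such that, for every $T$,
\begin{gather}
\rho_n\to\rho\ \text{ and }\ \rho_nu_n\to\rho u\ \text{ in }CH^{-1},\qquad u_n\wto u\ \text{ in }L^2H^1,\qquad \theta_n^b\wto\theta^b\ \text{ in }L^{r_2}W^{1,r_2},\label{c1}\\
\theta_n\to\theta\ \text{ in measure on }\Omega_T\cap\{\rho>0\},\qquad \iint\rho_n\big(|u_n-u|^2+|\theta_n-\theta|\big)\to0.\label{c2}
\end{gather}
Moreover, $\theta\in L^qL^{3q}$.
\end{lemma}
\begin{proof}
We define $\theta\ge0$ by requiring that $\theta^b$ be the weak limit of $\theta_n^b$. Since $q>b$, we have $\theta\in L^qL^{3q}$. The convergence of $\rho_n$ follows from the Arzel\`a--Ascoli theorem, and it implies $\rho_nu_n\wto\rho u$. The functions $\rho_nu_n(t)$ lie in a bounded subset of $L^r$, hence of $H^{-\sigma}$ for some $\sigma<1$. So $\rho_nu_n-\mathbb P_{N_n}(\rho_nu_n)\to0$ in $CH^{-1}$, while $\mathbb P_{N_n}(\rho_nu_n)$ is precompact in $CH^{-1}$ by \eqref{est2}. This proves \eqref{c1}. It follows that $\rho_nu_n\otimes u_n\wto\rho u\otimes u$, and expanding the square gives $\iint\rho_n|u_n-u|^2\to0$.

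Let $H(\theta)=h(\theta^b)$ and $f_n=H(\theta_n)$. Then $\theta|H'|+\theta^2|H''|\le C$ and $|\D f_n|\le C|\D\theta_n^{b/2}|$. Thus $f_n$ and $f_n^2$ are bounded in $L^2H^1$; we denote their weak limits by $f$ and $\overline{f^2}$. By \eqref{H}, \eqref{est1} and \eqref{est2}, $\pt(\rho_nf_n)$ is bounded in $L^1H^{-3}$. The Aubin--Lions--Simon lemma \cite{Sim} gives $\rho_nf_n\to\rho f$ in $L^2H^{-1}$. Writing $\rho_nf_n^2$ as $(\rho_nf_n)f_n$ and as $\rho_n(f_n^2)$, we find $\rho f^2=\rho\overline{f^2}$. Hence $f_n$ converges in measure on $\{\rho>0\}$. So does $\theta_n$, which is bounded in $L^1$, and its limit there is $\theta$.

On $\{\rho=0\}$ we have $\rho_n\to0$ in $L^1$. Therefore $\rho_n(\theta_n-\theta)\to0$ in measure on all of $\Omega_T$. This sequence is bounded in $L^{12/11}$, so it tends to zero in $L^1$.
\end{proof}

\subsection{The Galerkin limit}\label{sec32}

We now fix $\eps$, and denote the solution of \eqref{app} by $(\rho_N,u_N,\theta_N)$.

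\begin{proposition}\label{Gal}
Along a subsequence $N\to\infty$, for every $T$ and every $k<\infty$,
\[
\rho_N\to\rho\ \text{ and }\ p_N\to p\ \text{ in }L^k(\Omega_T),\qquad u_N\to u\ \text{ in }L^2H^1.
\]
The limit satisfies $\rho^{\pm1}\in L^\infty(\Omega_T)$ and the continuity equation with initial value $\rho_{0,\eps}$. It satisfies \eqref{mom} with $G=\nu(\rho)d-p$, $m_0=\rho_{0,\eps}u_{0,\eps}$ and $\delta=C\eps^{1/4}$, where $C$ is independent of $\eps$.
\end{proposition}
\begin{proof}
In Steps 1--3, constants may depend on $\eps$ and $T$.

\textbf{Step 1}: Weak limits.

By \eqref{Bern} and \eqref{est1}, $d_N$ is bounded in $L^2L^\infty$. Hence $\rho_N^{\pm1}$ and $p_N$ are bounded on $\Omega_T$. Also, $u_N$ is bounded in $L^4(\Omega_T)$. Let $(\rho,u,\theta)$ be the limit given by Lemma \ref{L4}, and put $p=R\rho\theta/(1+\eps\theta)$. Then $\rho$ solves the continuity equation. Since $\rho>0$, the temperatures converge in measure on $\Omega_T$, and
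\begin{equation}\label{pN}
|p_N-p|\le C|\rho_N-\rho|+e_N,\qquad e_N\to0\ \text{ in }L^2(\Omega_T).
\end{equation}
Using weak lower semicontinuity in $L^2L^k$ and letting $k\to\infty$, we also get
\begin{equation}\label{lsc}
\int_0^t\|d\|_\infty^2\,\dif t'\le\liminf_{N\to\infty}\int_0^t\|d_N\|_{2N}^2\,\dif t'<\infty.
\end{equation}

\textbf{Step 2}: Monotonicity.

We claim that $\limsup_NW_N(t)\le0$ for every $t\le T$, where
\[
W_N(t)=\int_0^t\!\!\int\Big(\mu\D u_N:\D(u_N-u)+\big((\mu+\lambda(\rho_N))d_N-p_N\big)(d_N-d)\Big).
\]
Let $v\in H^1(0,T;X_K)$ with $K$ fixed, and take $\phi=u_N-v$ in \eqref{app}. The inertial term equals
\[
\frac{\dif}{\dif t}\int\tfrac12\rho_N|u_N-v|^2+\int\rho_N(v_t+u_N\cdot\D v)\cdot(u_N-v).
\]
We treat the penalty with \eqref{Pi} and \eqref{lsc}, and the damping with the monotonicity of $w\mapsto|w|^2w$. Passing to the limit by Lemma \ref{L4}, we obtain
\begin{equation}\label{WN}
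\begin{aligned}
\limsup_{N\to\infty}W_N(t)\le{}&\frac12\int\rho_{0,\eps}|u_{0,\eps}-v(0)|^2-\int_0^t\!\!\int\rho(v_t+u\cdot\D v)\cdot(u-v)\\
&+\frac\eps2\int_0^t\big(\|\div v\|_\infty^2-\|d\|_\infty^2\big)\dif t'+\|v\|_{L^4(\Omega_T)}^3\|u-v\|_{L^4(\Omega_T)}+C\|u-v\|_{L^2H^1}.
\end{aligned}
\end{equation}
For $\tau>0$ define
\[
u^\tau(t)=e^{-t/\tau}u_{0,\eps}+\frac1\tau\int_0^te^{-(t-t')/\tau}u(t')\,\dif t',\qquad\text{so that}\quad\tau\pt u^\tau=u-u^\tau.
\]
The Fej\'er means of $u^\tau$ in $x$ converge to $u^\tau$ in $H^1(0,T;H^1)$, and they do not increase the sup norm of the divergence. So \eqref{WN} holds for $v=u^\tau$. For this choice, the first term on the right vanishes, and $-\rho v_t\cdot(u-v)\le0$. Jensen's inequality gives
\[
\int_0^t\|\div u^\tau\|_\infty^2\,\dif t'\le\tau\|\div u_{0,\eps}\|_\infty^2+\int_0^t\|d\|_\infty^2\,\dif t'.
\]
The convective term is at most $C\|u\|_{L^4(\Omega_T)}\|\D u^\tau\|_{L^2(\Omega_T)}\|u-u^\tau\|_{L^4(\Omega_T)}$. Since $u^\tau\to u$ in $L^2H^1\cap L^4(\Omega_T)$ as $\tau\to0$, the claim follows.

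\textbf{Step 3}: Strong convergence.

Let $Y(t)=\limsup_N\|\rho_N(t)-\rho(t)\|_2^2$. By weak convergence,
\begin{align*}
W_N(t)=o(1)+\int_0^t\!\!\int\Big(&\mu|\D(u_N-u)|^2+(\mu+\lambda(\rho_N))(d_N-d)^2\\
&+\big((\lambda(\rho_N)-\lambda(\rho))d-(p_N-p)\big)(d_N-d)\Big).
\end{align*}
Step 2, \eqref{pN}, Young's inequality and Fatou's lemma now give
\begin{equation}\label{Y1}
\limsup_{N\to\infty}\int_0^t\|\D(u_N-u)\|_2^2\,\dif t'\le C\int_0^t\big(1+\|d\|_\infty^2\big)Y\,\dif t'.
\end{equation}
On the other hand, by Lemma \ref{DL},
\[
\int(\rho_N\ln\rho_N-\rho\ln\rho)(t)=-\int_0^t\!\!\int(\rho_Nd_N-\rho d)=-\int_0^t\!\!\int(\rho_N-\rho)(d_N-d)+o(1).
\]
The function $z\ln z$ is uniformly convex on the range of the densities, and $\rho_N(t)\wto\rho(t)$. So the left-hand side is at least $c\|\rho_N(t)-\rho(t)\|_2^2+o(1)$. Together with \eqref{Y1}, this yields
\[
Y(t)\le C\int_0^t\big(1+\|d\|_\infty^2\big)Y\,\dif t'.
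\]
Hence $Y=0$. The stated convergences follow from \eqref{pN}, \eqref{Y1} and \eqref{c2}.

\textbf{Step 4}: The momentum equation.

By \eqref{Pi} and \eqref{est1}, with $C$ independent of $\eps$ and $N$,
\[
\Big|\iint\Pi_N\div\phi\Big|\le C\eps^{1/2}\|\div\phi\|_{L^2L^\infty},\qquad
\eps\Big|\iint|u_N|^2u_N\cdot\phi\Big|\le C\eps^{1/4}\|\phi\|_{L^4(\Omega_T)}.
\]
All the other terms in $\eqref{app}_2$ converge when $\phi\in C^1([0,T];X_K)$. This gives \eqref{mom} for such $\phi$, and by density for all smooth $\phi$.
\end{proof}

\subsection{Compactness of the density}\label{sec33}

Let $(\rho_n,u_n,p_n)$ be the limit in Proposition \ref{Gal} for $\eps=1/n$. Put
\[
d_n=\div u_n,\qquad G_n=\nu(\rho_n)d_n-p_n.
\]
Choose a solution $(\hat\rho_n,\hat u_n,\hat\theta_n)$ of \eqref{app}, with $\eps=1/n$ and $N\ge n$, such that
\begin{equation}\label{close}
\|\hat\rho_n-\rho_n\|_{L^\beta(\Omega_n)}+\|\hat u_n-u_n\|_{L^2(0,n;H^1)}+\|\hat p_n-p_n\|_{L^1(\Omega_n)}\le1/n.
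\end{equation}
Let $(\rho,u,\theta)$ be the limit of $(\hat\rho_n,\hat u_n,\hat\theta_n)$ given by Lemma \ref{L4}. We pass to further subsequences without comment.

The bounds of Proposition \ref{key} for $\rho$, $u$, $\sqrt\rho u$, $\sqrt\nu d$, $p$ and $\pt(\rho u)$ are inherited by $(\rho_n,u_n,p_n)$. By the Arzel\`a--Ascoli theorem and \eqref{close}, the statements about $\rho_n$ and $u_n$ in \eqref{c1} hold for this sequence too, with the same limit. Furthermore,
\begin{equation}\label{pn}
p_n-R\rho_n\theta\to0\quad\text{in }L^1(\Omega_T).
\end{equation}
Indeed, this sequence is bounded in $L^{12/11}$, and it tends to zero in measure by \eqref{c2} and \eqref{close}. By Lemma \ref{DL}, $(\rho_n,u_n)$ satisfies \eqref{ren} for every $B\in C^1((0,\infty))$.

So far the bulk stress is bounded only in $L^2L^1$. We first show that it does not concentrate.

\begin{lemma}\label{L5}
The sequences $\rho_n^\beta$ and $G_n$ are equi-integrable on $\Omega_T$.
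\end{lemma}
\begin{proof}
For $k\ge1$, apply Lemma \ref{flux} with $\psi=T-t$ and $B=\chi(\rho_n/k)$. Then $|B|\le\one_{\{\rho_n>k\}}$ and $|S|\le C|d_n|\one_{\{\rho_n>k\}}$. Also $|\{\rho_n(t)>k\}|\le M/k$ for every $t$. The following quantities are bounded: $p_n$ in $L^{12/11}(\Omega_T)$, $(G_n)_\Omega$ in $L^1(0,T)$, and, by \eqref{xiC}, $\xi_n$ in $L^\infty L^{r^*}$ and $\cC_n$ in $L^2L^{r_1}$. So \eqref{fluxid} and H\"older's inequality give, for some $\gamma>0$,
\[
\Big|\iint(T-t)\chi(\rho_n/k)\nu(\rho_n)d_n\Big|\le C_T\big(k^{-\gamma}+n^{-1/4}\big).
\]
Let $\Phi_k(z)=z\int_0^z\chi(y/k)\nu(y)y^{-2}\dif y$. Then $z\Phi_k'-\Phi_k=\chi(z/k)\nu(z)$, so the integral on the left equals $T\int\Phi_k(\rho_{0,1/n})-\iint\Phi_k(\rho_n)$. Since $cz^\beta\one_{\{z\ge4k\}}\le\Phi_k(z)\le Cz^\beta\one_{\{z>k\}}$, we deduce from \eqref{appdata} that
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\iint\rho_n^\beta\one_{\{\rho_n\ge4k\}}=0.
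\]
Thus $\nu(\rho_n)$ is equi-integrable. So is $\nu(\rho_n)d_n$, because $\sqrt{\nu(\rho_n)}d_n$ is bounded in $L^2(\Omega_T)$.
\end{proof}

We may therefore assume that $G_n\wto G$ in $L^1(\Omega_T)$. Then $(\rho,u,G)$ satisfies \eqref{mom} with $\delta=0$ and $m_0=\rho_0u_0$. We may also assume that $\rho_n$ generates a Young measure $\mathfrak m_{t,x}$ on $[0,\infty)$. We write $\av f=\int f(z)\,\dif\mathfrak m_{t,x}(z)$, so that $\av z=\rho$.

Let $B$ be admissible. By \eqref{ren} and the Arzel\`a--Ascoli theorem, $B(\rho_n)\to\av B$ in $CH^{-1}$. Hence $B(\rho_n)u_n\wto\av Bu$, and
\begin{equation}\label{avB}
\pt\av B+\div(\av Bu)=S_B,\qquad \av B|_{t=0}=B(\rho_0),
\end{equation}
where $S_B$ is the weak limit of $(B(\rho_n)-\rho_nB'(\rho_n))d_n$ in $L^2(\Omega_T)$.

\begin{lemma}\label{L6}
For every admissible $B$, we have $B(\rho_n)G_n\wto\av BG$ in $L^1(\Omega_T)$.
\end{lemma}
\begin{proof}
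Let $\psi\in C_c^\infty(\Omega_T)$. We compare \eqref{fluxid} for $(\rho_n,u_n,G_n,B(\rho_n))$ with \eqref{fluxid} for $(\rho,u,G,\av B)$. The terms containing $\xi_n$ converge, because $\xi_n\to\xi$ in $CL^2$. The term containing $(G_n)_\Omega$ converges, because $\int\psi B(\rho_n)$ converges uniformly in $t$. Finally,
\[
\iint\psi B(\rho_n)\cC_n=\iint u_n^i\Big(\rho_nu_n^j\cR_{ij}\big(\psi B(\rho_n)\big)-\psi B(\rho_n)\cR_{ij}(\rho_nu_n^j)\Big).
\]
By Lemma \ref{comm}, the bracket converges in $H^{-1}$ for every $t$. It is bounded in $L^\infty H^{-1}$, so it converges in $L^2H^{-1}$. Thus this term tends to $\iint\psi\av B\cC$. It follows that $\iint\psi B(\rho_n)G_n\to\iint\psi\av BG$, and the sequence $B(\rho_n)G_n$ is equi-integrable.
\end{proof}

The next lemma is the main step of the proof.

\begin{lemma}\label{L7}
The densities $\rho_n$ converge to $\rho$ in $L^\beta(\Omega_T)$.
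\end{lemma}
\begin{proof}
\textbf{Step 1}: A closed equation for the Young measure.

Define
\[
a(t,x,z)=\frac{G(t,x)+R\theta(t,x)z}{\nu(z)},\qquad g=|G|+\theta\in L^1(\Omega_T).
\]
Let $f(z)$ be a polynomial in $h(z)$. Then $f/\nu$ is admissible by \eqref{growth}. So Lemma \ref{L6} and \eqref{pn} give
\[
f(\rho_n)d_n=\frac{f(\rho_n)}{\nu(\rho_n)}(G_n+p_n)\wto\av{fa}.
\]
In particular $d=\av a$. Since $zh'=h(1-h)$, the function $B-zB'$ is a polynomial in $h$ whenever $B$ is. Therefore \eqref{avB} becomes
\begin{equation}\label{closed}
(\pt+u\cdot\D)\av B=\av{B(a-\av a)}-\av{zB'a}\qquad\text{for }B=h\text{ and }B=h^2.
\end{equation}

\textbf{Step 2}: An inequality for the variance.

Let $Z=\av{h^2}-\av h^2\in[0,1]$. By Lemma \ref{DL} and \eqref{closed}, $Z|_{t=0}=0$ and
\[
\dot Z=\big\langle(h-\av h)^2(a-\av a)\big\rangle-2\big\langle(h-\av h)\,zh'a\big\rangle.
\]
We have $|a|\le Cg$, so the first term is bounded by $CgZ$. For the second term, note that $z^2h'=h^2$, and that $|\nu'|/\nu^2\le C(1+z)^{-2}=Ch'$ by \eqref{growth}. Hence
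\[
|\partial_z(zh'a)|=\Big|G\,\partial_z\frac{h(1-h)}\nu+R\theta\,\partial_z\frac{h^2}\nu\Big|\le Cgh'.
\]
Thus $zh'a$ is a Lipschitz function of $h\in[0,1)$ with constant $Cg$. We may subtract its value at $\av h$ in the second term, because $\big\langle h-\av h\big\rangle=0$. This proves
\begin{equation}\label{Z}
|\dot Z|\le CgZ.
\end{equation}

\textbf{Step 3}: The logarithmic estimate.

For $k\ge1$ let $B_k(z)=z(1-\chi(z/k))$ and $w_k=\av{B_k}$. Then $0\le w_k\le2k$, and $w_k$ increases to $\rho$ as $k\to\infty$. Since $|B_k-zB_k'|\le Cz\one_{\{z>k\}}$,
\[
\|S_{B_k}\|_{L^1(\Omega_T)}\le C\sup_n\Big(\iint\frac{\rho_n^2}{\nu(\rho_n)}\one_{\{\rho_n>k\}}\Big)^{1/2}\|\sqrt{\nu(\rho_n)}d_n\|_{L^2(\Omega_T)}\le C_Tk^{1-\beta}.
\]
For $\delta>0$, Lemma \ref{DL}, \eqref{avB} and \eqref{Z} give, for $t\le T$,
\begin{align*}
\int w_k\ln\Big(1+\frac Z\delta\Big)(t)&=\int_0^t\!\!\int\Big(\frac{w_k\dot Z}{\delta+Z}+S_{B_k}\ln\Big(1+\frac Z\delta\Big)\Big)\\
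&\le Ck\iint g+C_Tk^{1-\beta}\ln\Big(1+\frac1\delta\Big).
\end{align*}
Divide by $\ln(1+1/\delta)$ and let $\delta\to0$. By Fatou's lemma, $\int w_k\one_{\{Z>0\}}\le C_Tk^{1-\beta}$. Letting $k\to\infty$, we find that $Z=0$ almost everywhere on $\{\rho>0\}$. On $\{\rho=0\}$ the Young measure is the Dirac mass at $0$, so $Z=0$ there too.

Since $h$ is injective, $\mathfrak m_{t,x}$ is a Dirac mass almost everywhere. Hence $\rho_n\to\rho$ in measure, and Lemma \ref{L5} gives convergence in $L^\beta(\Omega_T)$.
\end{proof}

\subsection{Proof of Theorem \ref{th}}\label{sec34}

By Lemma \ref{L7}, $\sqrt{\nu(\rho_n)}\to\sqrt{\nu(\rho)}$ in $L^2(\Omega_T)$. Hence $\sqrt{\nu(\rho_n)}d_n\wto\sqrt{\nu(\rho)}d$ in $L^2(\Omega_T)$, and $G=\nu(\rho)d-R\rho\theta$. This proves (ii) in Definition \ref{def}. Part (i) follows from \eqref{c1}, \eqref{avB} and Lemma \ref{L7}.

For (iii) and (iv) we use $(\hat\rho_n,\hat u_n,\hat\theta_n)$. By \eqref{close}, $\hat\rho_n\to\rho$ in $L^\beta(\Omega_T)$. Together with \eqref{c2}, this gives
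\begin{equation}\label{strong}
\sqrt{\hat\rho_n}\to\sqrt\rho\ \text{ and }\ \sqrt{\hat\rho_n}\,\hat u_n\to\sqrt\rho\,u\ \text{ in }L^2(\Omega_T),\qquad \hat\rho_n\hat\theta_n\to\rho\theta\ \text{ in }L^1(\Omega_T).
\end{equation}
Since $E_{1/n}\to E$, we obtain (iv). By Fatou's lemma, the bounds for $\rho\ln\rho$, $\rho\ln\theta$ and $\sqrt\rho\ln\theta$ in Proposition \ref{key} pass to the limit. In particular, $\theta>0$ almost everywhere on $\{\rho>0\}$.

We now test \eqref{appent} with $\varphi\ge0$ and discard the nonnegative term $(\Pi d+\eps|u|^4)/\theta$. The term $\eps pd$ tends to zero in $L^1(\Omega_T)$ by \eqref{est2}. The initial term converges by \eqref{appdata}, and the entropy flux converges by \eqref{c1}. The sequence $\sqrt{\hat\rho_n}\,\hat s_n$ is bounded in $L^2(\Omega_T)$, and it converges in measure to $\sqrt\rho\,s$ on $\{\rho>0\}$. So its weak limit equals $\sqrt\rho\,s$ on that set. By \eqref{strong}, $\hat\rho_n\hat s_n\wto\rho s$ and $\hat\rho_n\hat s_n\hat u_n\wto\rho su$ in $L^1(\Omega_T)$.

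It remains to treat the entropy production. For $0<\sigma\le1$, the function $(V,y)\mapsto|V|^2/y^\sigma$ is convex and lower semicontinuous on $\R^m\times[0,\infty)$. Its integral against $\varphi$ is therefore weakly lower semicontinuous in $L^1$. For the thermal part, we use
\[
\frac{\kappa|\D\theta|^2}{\theta^2}=\frac{\kappa_0}{b^2}\frac{|\D\theta^b|^2}{\theta^b}=\frac{4\kappa_0}{b^2}|\D\theta^{b/2}|^2
\]
and take $V=\D\theta^b$, $y=\theta^b$ and $\sigma=1$. This also shows that $\theta^{b/2}\in L^2H^1$. For the viscous part, \eqref{diss} gives $\T:\D u=|V|^2$ with
\[
V=\Big(\sqrt{2\mu}\,\big(\frD(u)-\tfrac d3\mathbb I_3\big),\ \sqrt{\lambda(\rho)+\tfrac23\mu}\;d\Big).
\]
The corresponding approximations converge weakly to $V$ in $L^2(\Omega_T)$. If $b\ge1$, we take $y=\theta^b$ and $\sigma=1/b$. If $b<1$, we restrict the integral to $\{\rho>0\}$, where $\hat\theta_n\to\theta$ in $L^1$ by \eqref{c2} and \eqref{est2}, and take $y=\theta$ and $\sigma=1$. This proves (iii).

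The first three terms in the time integral in \eqref{global} are bounded by \eqref{est1} and lower semicontinuity. For the last term, take $L=2L_0$. Then
\[
\|\theta\one_{\{\theta>L\}}\|_3\le\|\theta\one_{\{\theta>L\}}\|_{3q}^q\le C\|(\theta^b-L_0^b)_+\|_{3q/b}^{q/b}.
\]
The right-hand side is a convex function of $\theta^b$, since $q>b$. So its time integral is bounded by \eqref{est1} and \eqref{c1}. The proof of Theorem \ref{th} is complete. \qed

\section{Asymptotic Behavior}\label{sec4}

In this section we prove Theorem \ref{th2}. Let $(\rho,u,\theta)$ be a global weak solution satisfying \eqref{global}. By (i) and (ii), mass and momentum are conserved. After a Galilean transformation we may assume that $\bar u=0$, so that $\int\rho u=0$ and $E=M\bar\theta$. Let $\cN(t)$ be the integrand of the time integral in \eqref{global}; thus $\cN\in L^1(0,\infty)$. Constants may now depend on the solution, but not on time.

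\begin{lemma}\label{L8}
For almost every $t$ there is a number $\theta_*\in[C^{-1},C]$ such that, after enlarging $L$,
\begin{equation}\label{thetastar}
\theta_*\le L,\qquad \|(\theta-\theta_*)\one_{\{\theta\le L\}}\|_6\le C\sqrt\cN,\qquad \|(\theta-\theta_*)\one_{\{\theta>L\}}\|_3\le\cN.
\end{equation}
Moreover,
\begin{equation}\label{rhou}
\int\rho|u|^2\le C\|\rho\|_{3/2}\,\cN,\qquad \|\rho u\|_r\le C\|\rho\|_\beta\sqrt\cN.
\end{equation}
\end{lemma}
\begin{proof}
Choose $\theta_*$ so that each of the sets $\{\theta\le\theta_*\}$ and $\{\theta\ge\theta_*\}$ carries at least half of the mass. Then $\frac M2|\ln\theta_*|\le\int\rho|\ln\theta|\le C$. Lemma \ref{Poin}, applied to the positive and negative parts of $\theta^{b/2}-\theta_*^{b/2}$, gives $\|\theta^{b/2}-\theta_*^{b/2}\|_6\le C\sqrt\cN$. On $\{\theta\le L\}$ we have $|\theta-\theta_*|\le C|\theta^{b/2}-\theta_*^{b/2}|$, and \eqref{thetastar} follows.

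Since $\int\rho u=0$, we have $\int\rho|u|^2\le\int\rho|u-(u)_\Omega|^2$. Now \eqref{rhou} follows from Sobolev's inequality and $\|\rho u\|_r\le\|\rho\|_\beta^{1/2}\|\sqrt\rho u\|_2$.
\end{proof}

From now on, $h$ stands for $h(\rho)$. Define
\[
V=\int\frac{(\rho-M)^2}{(1+M)(1+\rho)}.
\]
Using $\int\rho=M$ and $\rho h=\rho-h$, one checks that
\begin{equation}\label{V}
V=\int\rho\big(h-(h)_\Omega\big)=(1+M)\big(h(M)-(h)_\Omega\big)\le M.
\end{equation}
Since $h-h(M)=(\rho-M)/((1+\rho)(1+M))$, we also have
\begin{equation}\label{V2}
\int\rho\big(h-(h)_\Omega\big)^2+\|\rho-M\|_1^2\le CV.
\end{equation}

\begin{lemma}\label{L9}
We have $\sup_{t\ge0}\|\rho(t)\|_\beta+\int_0^\infty V\,\dif t<\infty$.
\end{lemma}
\begin{proof}
Let
\[
\Phi(z)=z\int_M^z\frac{\nu(y)(h(y)-h(M))}{y^2}\,\dif y.
\]
This function extends continuously to $z=0$. It satisfies $z\Phi'-\Phi=\nu(z)(h(z)-h(M))$ and $C^{-1}z^\beta-C\le\Phi\le C(1+z^\beta)$. If we insert the factor $1-\chi(y/k)$ in the integral, we obtain the sum of a linear function and an admissible one, to which \eqref{ren} applies. Letting $k\to\infty$ by dominated convergence, we get
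\begin{equation}\label{Phi}
\frac{\dif}{\dif t}\int\Phi(\rho)=-\int\nu d\,\big(h-h(M)\big).
\end{equation}
Next, apply Lemma \ref{flux} with $\delta=0$, $G=\nu d-P$, $B=h$, $S=h^2d$ and $\psi=\psi(t)$. It gives
\[
\frac{\dif}{\dif t}\int\xi h=\int(\nu d-P)\big(h-(h)_\Omega\big)+\int\big(\xi h^2d-h\cC\big).
\]
Adding this to \eqref{Phi} and using \eqref{V}, we obtain
\begin{equation}\label{Lyap}
\frac{\dif}{\dif t}\int\big(\Phi(\rho)+\xi h\big)+\int P\big(h-(h)_\Omega\big)=\frac V{1+M}\int\nu d+\int\big(\xi h^2d-h\cC\big).
\end{equation}

Put $Y=1+\int\rho^\beta$, and note that $\|\rho\|_{3/2}\le\|\rho\|_\beta\le Y$. By \eqref{thetastar}, \eqref{V} and \eqref{V2},
\begin{align*}
\int P\big(h-(h)_\Omega\big)&=R\theta_*V+R\int\rho(\theta-\theta_*)\big(h-(h)_\Omega\big)\\
&\ge R\theta_*V-C\sqrt{VY\cN}-CY\cN\ge2cV-CY\cN
\end{align*}
for some $c>0$. Since $V\le M$, the first term on the right of \eqref{Lyap} is at most $CV\sqrt{Y\cN}\le cV+CY\cN$. By \eqref{xiC} and \eqref{rhou}, the second term is at most $CY\cN$.

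Finally, the conservation of energy gives $|\int\xi h|\le C\|\rho u\|_r\le C\sqrt Y$. So for a large constant $C_1$, the function $\mathcal Y=C_1+\int(\Phi(\rho)+\xi h)$ satisfies $C^{-1}Y\le\mathcal Y\le CY$. We have shown that
\[
\mathcal Y'+cV\le C\cN\mathcal Y.
\]
Gronwall's inequality and the weak continuity of $\rho$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemma \ref{L9} and \eqref{mean}, $\|u\|_{H^1}^2\le C\cN$. Together with \eqref{V2} and Lemma \ref{L9}, this proves \eqref{unif}.

By \eqref{V} and \eqref{ren}, $|V'|=(1+M)|\int h^2d|\le C\sqrt\cN$. So $V$ agrees almost everywhere with a uniformly continuous integrable function, which must tend to zero. By \eqref{V2} and the weak continuity of $\rho$, we get $\|\rho(t)-M\|_1\to0$. Interpolation with the bound in $L^\beta$ gives convergence in $L^k$ for $k<\beta$.

For the temperature, \eqref{thetastar} gives $\|\theta-\theta_*\|_3\le C(\sqrt\cN+\cN)$. By the conservation of energy, \eqref{rhou} and Lemma \ref{L9},
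\[
M|\bar\theta-\theta_*|\le\int\rho|\theta-\theta_*|+\frac12\int\rho|u|^2\le C\big(\sqrt\cN+\cN\big).
\]
Hence $\|\theta-\bar\theta\|_3\le C(\sqrt\cN+\cN)$ for almost every $t$. Since $\int_t^{t+1}\cN\,\dif\tau\to0$, the limit \eqref{conv} follows.
\end{proof}

\end{document}
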